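\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand\qed{{\unskip\nobreak\hfill$\Box$\par}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Mat}{{\mathfrak M}}
\newcommand{\ox}{\otimes}
\newcommand{\wox}{\mathbin{\overline{\otimes}}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\D}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip\noindent{\em Proof.}\ }

\title{The Potential of the Duality Transform:\\
Determinants and Free Fisher Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the free Fisher information is finite, the logarithmic potential of
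Voiculescu's duality transform is shown to stay at a bounded distance from the
semicircular one, up to the boundary and at all matricial levels at once.
The consequences include a dimension-free Remez inequality for
Fuglede--Kadison determinants, regularity and stability of the Brown measures
of noncommutative rational functions, and the optimal rate for such functions
in the multivariable free central limit theorem.
\end{abstract}

\section{Introduction}

In one variable, free probability relies on boundary values of the Cauchy
transform. For variables with an algebra $B$ of noncommuting scalars,
Voiculescu \cite{V3} constructed a substitute, the duality transform of the
coalgebra of $\p_{X:B}$. It turns the conjugate variable into the square of
the transform of the trace, and positivity into dual positivity. The transform
is defined on the matricial resolvent sets. Kernels, distribution functions,
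determinants and Brown measures have to be read at the boundary of these sets,
where the usual resolvent estimates break down.

Finite free Fisher information is known to give some control there. It excludes
atoms for nonconstant selfadjoint polynomials (\cite{CS}, \cite{MSW}) and makes
their distribution functions H\"older continuous \cite{BM1}. It forces the
variables to generate the free field, and it gives H\"older continuity for
pencils whose covariance satisfies a flatness condition \cite{MSY}. Kernels of
pencils with operator coefficients are studied in \cite{AMTS}. More is known
for semicircular systems, where exact equations are available: positivity of
Novikov--Shubin invariants \cite{SS}, formulas for determinants (\cite{MS},
\cite{K2}), and Brown measures of polynomials \cite{CKMYZ}.

Our main result is that every tuple of finite free Fisher information behaves
at the boundary like a semicircular system, uniformly over all pencils. Let
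$X=(X_1,\dots,X_n)$ have conjugate variables $J=(J_1,\dots,J_n)$ over $B$, and
let $S$ be a semicircular system free from $B$. Write $|Z|^2$ for the largest
eigenvalue of the Gram matrix of a tuple $Z$, so that $|J|^2\le\Phi^*(X:B)$.
For every pencil $L(x)=b-\sum a_j\ox x_j$, with $a_j\in\Mat_k(\C)$ and
$b\in\Mat_k(B)$, the normalized Fuglede--Kadison determinants satisfy
\[
e^{-\frac\pi2|X-J|}\,\D(L(S))\le\D(L(X))\le e^{\frac\pi2|X-J|}\,\D(L(S)).
\]
If $L$ is selfadjoint, the distribution functions of $L(X)$ and $L(S)$ differ
by at most $\frac12|X-J|$. Moreover $X$ nearly maximizes all these
determinants simultaneously: for every tuple $Y$, selfadjoint or not,
\[
\D(L(Y))\le e^{5/2}\,|J|\,(2|X|+|Y|)\,\D(L(X)).
\]
Nothing is assumed about the coefficients, and the constants do not involve
$k$, $n$ or $B$. One may even replace $\Mat_k(\C)$ by any tracial von Neumann
algebra. The closest classical statements are Shimizu's inequality \cite{Sh}
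and the inequalities of Remez type in \cite{CW}.

There are three groups of applications. Determinants are bounded below by
Gurvits's capacity, and the Jacobian of a polynomial map has positive
determinant as soon as the map is dominant on matrices of one size. Every full
pencil has a power bound on its small singular values, and Brown measures of
rational functions vary continuously under a bound on the Fisher information.
In the free central limit theorem for $m$ tuples, every selfadjoint polynomial
or rational function converges in Kolmogorov distance at the rate $m^{-1/2}$.
This rate was known for one variable (\cite{CG}, \cite{K1}), while the rates
for polynomials in \cite{BM2} worsen with the degree.

The proof combines the two properties of the duality transform mentioned above
with subordination \cite{V2}. The basic inequality (4.1) is the imaginary part
of the Dyson equation, which was exploited in \cite{Bi} and \cite{AEK}. The
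interpolation with a semicircular system is the one used for Gaussian matrices
in \cite{CGP} and \cite{BBvH}. The new observation is that, after a similarity
which the trace does not see, (4.1) bounds the gradient of the potential with
no reference to the coefficients.

Our results concern operators. We prove nothing about eigenvalues of random
matrices or about microstates entropy, and the hypothesis cannot be weakened to
finiteness of $\chi^*$ (Remark 5.4).

The rest of the paper is arranged as follows.

Section 2 fixes notation.

Section 3 defines the potential and describes its boundary values.

Section 4 derives the estimates which come from dual positivity.

Section 5 proves the comparison theorem.

Section 6 proves the Remez inequality and treats capacity and Jacobians.

Section 7 concerns small singular values and Brown measures.

Section 8 gives the application to the central limit theorem.

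\section{Preliminaries on Conjugate Variables and Determinants}

\head{2.1.} Throughout, $(M,\tau)$ and $(N,\tr)$ are von Neumann algebras with
faithful normal tracial states and $1\in B\subset M$ is a von Neumann
subalgebra. By $S=(S_1,\dots,S_n)$ we denote a standard semicircular system
free from $M$, and $\widetilde M=M*W^*(S)$. On $N\wox\widetilde M$ we use the
trace $\ph=\tr\ox\tau$ and the trace-preserving conditional expectations $E$
onto $N=N\ox1$ and $E_M$ onto $N\wox M$.

For $a\in N^n$ and $Z\in L^2(\widetilde M)^n$ put
\[
a\cdot Z=\sum_j a_j\ox Z_j,\qquad
|Z|=\sup\Big\{\Big\|\sum_j\lambda_jZ_j\Big\|_2:\ \lambda\in\C^n,\
\sum_j|\lambda_j|^2=1\Big\}.
\]
Then $|Z^*|=|Z|$, and diagonalizing the Gram matrix gives
\[
\|a\cdot Z\|_2^2\le|Z|^2\sum_j\|a_j\|_2^2. \tag{2.1}
\]

\head{2.2.} The letter $X$ always denotes an $n$-tuple of selfadjoint elements
of $M$. A {\em conjugate system} for $X$ over $B$ is a tuple $J$ in
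$L^2(W^*(B,X))$ such that
\[
\tau(J_jP(X))=(\tau\ox\tau)((\p_jP)(X)),\qquad P\in B\langle x_1,\dots,x_n\rangle ,
\]
where $\p_j$ is the derivation with $\p_jB=0$ and $\p_jx_i=\delta_{ij}1\ox1$.
The free Fisher information is $\Phi^*(X:B)=\sum\|J_j\|_2^2$.

We use two facts from \cite{V1}. The system $S$ is its own conjugate system
over $M$. For $t>0$ the tuple $X+tS$ has a conjugate system over $B$, which is
the conditional expectation of $J$ onto $W^*(B,X+tS)$ whenever $J$ exists.

Other tuples with a conjugate system over $\C$ are free variables with
densities in $L^3$ \cite{V1}, solutions of the Schwinger--Dyson equation of any
polynomial potential, and $q$-Gaussians with $|q|<1$ \cite{MiS}.

\head{2.3.} The distribution of a selfadjoint operator $A$ is denoted by
$\mu_A$. The Kolmogorov distance $d_K$ is the uniform distance between
distribution functions. The determinant \cite{FK} is
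$\D(A)=\exp\int\log x\,d\mu_{|A|}(x)$, always for a normalized trace. It is
multiplicative, and
\[
\D(A)=\D(A^*)\le\|A\|_1\le\|A\|_2,\qquad \D(e^A)=e^{\re\ph(A)}.
\]
Put $\D_\e(A)=\D(A^*A+\e^2)^{1/2}$. As $\e\downarrow0$, this decreases to
$\D(A)$, and $\log\D_\e(A)/\log\e$ tends to $\dim\ker A:=\mu_{|A|}(\{0\})$.

\head{2.4.} A {\em pencil} is an expression $L(x)=b-a\cdot x$ with $a\in N^n$
and $b\in N\wox B$. It is {\em selfadjoint} if $b$ and the $a_j$ are. For an
operator $A$ we write
\[
\hat A=\begin{pmatrix}0&A\\A^*&0\end{pmatrix}.
\]
Then $\hat L(x)=\hat b-\hat a\cdot x$ is a selfadjoint pencil with coefficient
algebra $\Mat_2(N)$. Since $|A|$ and $|A^*|$ have the same distribution,
$\D(\hat A+i\e)=\D_\e(A)$.

\section{The Potential of the Duality Transform}

In this section and the next, $a\in N^n$ is selfadjoint unless otherwise
stated, and
\[
\eta(h)=\sum_ja_jha_j,\qquad h\in N.
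\]
The map $\eta$ is positive and $\tr(h\eta(h'))=\tr(\eta(h)h')$.

\head{3.1. Definition.} {\em Let $b\in N\wox B$ satisfy $\im b\ge\e$ for some
$\e>0$. The potential of $X$ at $(a,b)$ is
\[
\La(X)=\La_{a,b}(X)=\ph(\log(b-a\cdot X)),
\]
where $\log$ is the principal branch on the upper half-plane.}
\medskip

Its real part is $\log\D(b-a\cdot X)$. Along a norm-differentiable path of
operators $A_u$ with positive invertible imaginary parts, the holomorphic
functional calculus and the trace property give
\[
\frac{d}{du}\ph(\log A_u)=\ph(A_u^{-1}A_u'). \tag{3.1}
\]
So the gradient of $\La$ with respect to $b$, in the directions of $N$, is
$E((b-a\cdot X)^{-1})$. For $n=1$, $N=\Mat_k(\C)$ and $a=1$ this is, up to
sign, the duality transform $U_k(\tau)(b)$ of \cite{V3}. The next lemma is the
relation between conjugate variables and dual multiplication
(\cite{V3}, 9.6 and 9.15) in the generality we need.

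\head{3.2. Lemma.} {\em Suppose $X$ has a conjugate system $J$ over $B$. Let
$b$ be as in 3.1 and $r=(b-a\cdot X)^{-1}$. For every $c\in N\wox B$,
\[
\ph((a\cdot J)\,rc)=\ph(\eta(E(r))\,rc).
\]}
\pf Write $A=a\cdot X$. For $c_0,\dots,c_m\in N\wox B$ we have
\[
\ph((a\cdot J)\,c_0Ac_1\cdots Ac_m)
=\sum_{l=1}^m\ph\big(\eta(E(c_0A\cdots Ac_{l-1}))\,c_lA\cdots Ac_m\big).
\]
For elementary tensors this is the definition of $J$. It extends to all $c_i$
because both sides are linear and ultraweakly continuous in each of them.
Replace $b$ by $b+z$. For large $|z|$ the assertion follows by summing the
series $r=\sum_m(b+z)^{-1}(A(b+z)^{-1})^m$. Both sides are analytic on
$\im z>-\e$, so it holds at $z=0$. \qed

\head{3.3. Definition.} {\em For selfadjoint $n$-tuples $X,Y$ put
\[
d(X,Y)=\sup|\La_{a,b}(X)-\La_{a,b}(Y)|\in[0,\infty],
\]
the supremum being over all $(N,\tr)$, all selfadjoint $a\in N^n$ and all $b$
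as in 3.1.}
\medskip

This depends only on the joint distributions of $X$ with $B$ and of $Y$ with
$B$, and it satisfies the triangle inequality.

\head{3.4. Proposition.} {\em Let $d=d(X,Y)<\infty$ and let $L$ be any pencil.

{\rm(i)} $e^{-d}\D(L(Y))\le\D(L(X))\le e^d\D(L(Y))$ and
$\dim\ker L(X)=\dim\ker L(Y)$.

{\rm(ii)} If $L$ is selfadjoint, then $d_K(\mu_{L(X)},\mu_{L(Y)})\le d/\pi$.}

\pf The real part of the potential at $(\hat a,\hat b+i\e)$ is
$\log\D_\e(L(X))$. So (i) follows from 2.3. If $L$ is selfadjoint and $x$ is
real, the imaginary part of the potential at $(a,b-x+i\e)$ is
$\int\arg(y-x+i\e)\,d\mu_{L(X)}(y)$. When $x$ is not an atom, this tends to
$\pi\mu_{L(X)}((-\infty,x])$. Hence (ii) holds off a countable set of points
$x$, and everywhere by right continuity. \qed

\section{Subordination and Dual Positivity}

\head{4.1.} Fix $t>0$ and $T\in N\wox M$ with $\im T\ge\e>0$. Put
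\[
R=(T-t\,a\cdot S)^{-1},\qquad r=E_M(R),\qquad G=E(R)=E(r),
\]
\[
H=-\im G,\qquad W=\e+t^2\eta(H).
\]
Since $-\im R=R(\im T)R^*\ge\e RR^*$, both $H$ and $W$ are positive invertible
elements of $N$. The following identities are known in various forms (see
\cite{V2} for subordination, and \cite{K2} for determinants), and we include
the short proof.

\head{4.2. Lemma.} {\em With this notation,

{\rm(i)} $r=(T-t^2\eta(G))^{-1}$,

{\rm(ii)} $\frac{d}{dt}\ph(\log(T-t\,a\cdot S))=-t\tr(G\eta(G))$,

{\rm(iii)} $\ph(\log(T-t\,a\cdot S))=\ph(\log r^{-1})+\frac{t^2}2\tr(G\eta(G))$.}

\pf Apply Lemma 3.2 to $S$ over $M$, with $ta$ in place of $a$. As $c$ ranges
over $N\wox M$, it gives
\[
E_M((a\cdot S)R)=t\,\eta(G)\,r.
\]
Applying $E_M$ to $(T-t\,a\cdot S)R=1$ we get $(T-t^2\eta(G))r=1$. The first
factor has imaginary part at least $W$, so it is invertible. This is (i).
The same display and (3.1) give (ii).

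By (i), (3.1) and the symmetry of $\eta$, the derivative in $t$ of the right
side of (iii) is
\[
-\tr\big(G(2t\eta(G)+t^2\eta(G'))\big)+t\tr(G\eta(G))+t^2\tr(G\eta(G'))
=-t\tr(G\eta(G)).
\]
The two sides of (iii) agree at $t=0$, so they are equal. \qed
\medskip

The map $h\mapsto E(rhr^*)$ is, up to sign, the difference quotient of the
duality transform whose positivity is studied in Sections 8 and 9 of
\cite{V3}. Evaluating it at $W$ gives all our estimates.

\head{4.3. Lemma.} {\em We have

{\rm(i)} $\|H^{-1/2}rW^{1/2}\|_2\le1$,

{\rm(ii)} $t^2\sum_j\|W^{-1/2}a_jH^{1/2}\|_2^2\le1$,

{\rm(iii)} $t\,|\ph(r\,(a\cdot Z))|\le|Z|$ for all $Z\in L^2(M)^n$,

{\rm(iv)} $t^2\|W^{-1/2}\eta(G)H^{1/2}\|_2\le1$ and $t^2|\tr(G\eta(G))|\le1$,

{\rm(v)} $t^2\tr(H\eta(H))\le1$.}

\pf By 4.2(i), $\im r^{-1}\ge W$. Hence
$-\im r=r(\im r^{-1})r^*\ge rWr^*$. Applying $E$ and the Schwarz inequality for
$E$ gives
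\[
GWG^*\le E(rWr^*)\le H. \tag{4.1}
\]
The square of the norm in (i) is $\tr(H^{-1}E(rWr^*))\le1$. The left side of
(ii) is $\tr(W^{-1}t^2\eta(H))\le1$.

For (iii), the trace property gives
\[
\ph(r\,(a\cdot Z))=\ph\big((H^{-1/2}rW^{1/2})\,(W^{-1/2}(a\cdot Z)H^{1/2})\big).
\]
The first factor has $2$-norm at most $1$. By (2.1) and (ii), the second has
$2$-norm at most $|Z|/t$.

For (iv), write $W^{-1/2}\eta(G)H^{1/2}=\sum y_jz_j$, where
$y_j=W^{-1/2}a_jGW^{1/2}$ and $z_j=W^{-1/2}a_jH^{1/2}$. By (4.1),
\[
\sum_jy_jy_j^*=W^{-1/2}\eta(GWG^*)W^{-1/2}\le t^{-2}.
\]
Together with (ii) this gives the first inequality. The second follows from it
and (i) as in (iii), since $\tr(G\eta(G))=\ph(r\eta(G))$.

Finally $\im(W^{-1/2}r^{-1}W^{-1/2})\ge1$, so $\|W^{1/2}rW^{1/2}\|\le1$. Thus
$\tr(HW)\le1$, which implies (v). \qed

\head{4.4. Remark.} Let $a\in N^n$ and $A\in N\wox M$ be arbitrary, and put
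$A_t=A-t\,a\cdot S$. Apply 4.1 over $\Mat_2(N)$ to $\hat a$ and $T=\hat A+i\e$.
Then $H=h_1\oplus h_2$ and $W=w_1\oplus w_2$ are block diagonal, with
\[
h_1=E(\e(A_tA_t^*+\e^2)^{-1}),\qquad h_2=E(\e(A_t^*A_t+\e^2)^{-1}),
\]
\[
w_1=\e+t^2\sum_ja_jh_2a_j^*,\qquad w_2=\e+t^2\sum_ja_j^*h_1a_j.
\]
In particular
\[
t^2\sum_j\|w_1^{-1/2}a_jh_2^{1/2}\|_2^2\le1,\qquad
t^2\sum_j\|w_2^{-1/2}a_j^*h_1^{1/2}\|_2^2\le1, \tag{4.2}
\]
and 4.3(v) becomes
\[
t^2\sum_j\tr(h_1a_jh_2a_j^*)\le1. \tag{4.3}
\]
Taking real parts in 4.2(iii) and using 4.3(iv), we also get
\[
\D(r)^{-1}\le\sqrt e\,\D_\e(A_t). \tag{4.4}
\]

\section{The Comparison Theorem}

\head{5.1. Theorem.} {\em Let $X,Y$ be selfadjoint tuples in $M$ and $t,t'>0$.
Then

{\rm(i)} $d(X+tS,Y+tS)\le|X-Y|/t$ and $d(X+tS,X+t'S)\le|\log(t/t')|$.

\noindent If $X$ has a conjugate system $J$ over $B$, then

{\rm(ii)} $d(X,X+tS)\le t|J|$,

{\rm(iii)} $d(X,S)\le\frac\pi2|X-J|$,

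{\rm(iv)} $d(X,|X|S)\le2+\log(|X|\,|J|)$.}

\pf Fix $N,a,b$ as in Definition 3.3.

(i) Let $Z=Y-X$ and use 4.1 with $T=b-a\cdot(X+uZ)$. By (3.1),
\[
\frac d{du}\La(X+uZ+tS)=-\ph(R\,(a\cdot Z))=-\ph(r\,(a\cdot Z)).
\]
By 4.3(iii) this has modulus at most $|Z|/t$. By 4.2(ii) and 4.3(iv), the
derivative of $\La(X+tS)$ in $t$ has modulus at most $1/t$. Integrating gives
both bounds.

(ii) For $c\ge0$, use 4.1 with $T=b-c\,a\cdot X$. By 4.2(i),
\[
r=(\omega-c\,a\cdot X)^{-1},\qquad\omega=b-t^2\eta(G)\in N\wox B,
\]
and $\im\omega\ge\im b$. If $c>0$, Lemma 3.2 applied to $X$, $ca$ and $\omega$
gives
\[
\ph(r\,(a\cdot J))=c\tr(G\eta(G)). \tag{5.1}
\]
Take $c=1$. Then 4.2(ii) says that $\frac d{dt}\La(X+tS)=-t\,\ph(r\,(a\cdot J))$,
which has modulus at most $|J|$ by 4.3(iii).

(iii) Take $c=\cos\theta$ and $t=\sin\theta$ with $0<\theta<\pi/2$. By (3.1),
4.2(ii) and (5.1),
\[
\frac d{d\theta}\La(cX+tS)=t\,\ph(r\,(a\cdot X))-ct\tr(G\eta(G))
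=t\,\ph\big(r\,(a\cdot(X-J))\big).
\]
By 4.3(iii) the modulus is at most $|X-J|$. Integrate over $\theta$.

(iv) Since $\tau(J_1X_1)=1$, we have $|X|\,|J|\ge1$. Pass from $X$ to
$X+|J|^{-1}S$, then to $X+|X|S$, then to $|X|S$. By (ii) and (i) the three
distances are at most $1$, $\log(|X|\,|J|)$ and $1$. \qed
\medskip

Part (iii) and Proposition 3.4 give the first two assertions of the
introduction.

\head{5.2. Remark.} The constant $\pi/2$ cannot be replaced by a number less
than $1$. Indeed, take $n=1$, $B=\C$ and $X=S+m$ with $m$ a small real number.
Then $|X-J|=|m|$, and the Cauchy transform of $S$ has modulus $1$ on $[-2,2]$.

If $B=\C$ and the $X_j$ are centered and free, the $X_j-J_j$ are orthogonal.
Then $|X-J|=\max_j\|X_j-J_j\|_2$, and the bound does not grow with $n$.

\head{5.3. Corollary.} {\em Let $X$ be arbitrary and let $J^t$ be the conjugate
system of $X+tS$ over $B$. Then
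\[
d(X,S)\le|X|+2\sqrt3\int_0^1|J^t|\,dt.
\]}
\pf In distribution, $X+2tS$ is obtained from $X+tS$ by adding a free
semicircular system multiplied by $\sqrt3\,t$. By 2.2, $|J^t|$ is
nonincreasing. So 5.1(ii) gives
\[
d(X+tS,X+2tS)\le\sqrt3\,t|J^t|\le2\sqrt3\int_{t/2}^t|J^u|\,du.
\]
Sum over $t=2^{-m}$, $m\ge1$, noting that $\La_{a,b}(X+tS)\to\La_{a,b}(X)$ as
$t\to0$. Finally $d(X+S,S)\le|X|$ by 5.1(i). \qed

\head{5.4. Remark.} Finiteness of $\chi^*(X:B)$ amounts to
$\int_0^1t|J^t|^2dt<\infty$. By Cauchy--Schwarz, inserting a weight
$(1+|\log t|)^{1+\delta}$ with $\delta>0$ in this integral makes $d(X,S)$
finite. Some strengthening is necessary. A variable with density proportional
to $1/(x\log^2x)$ on $(0,1/2)$ has finite free entropy and determinant zero.

\section{Maximality of Determinants}

\head{6.1. Theorem.} {\em Let $L$ be any pencil and let $Y$ be any $n$-tuple,
not necessarily selfadjoint, in a tracial von Neumann algebra containing $B$.
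Then
\[
\D(L(Y))\le\sqrt e\,(2+|Y|)\,\D(L(S)).
\]
If $X$ has a conjugate system $J$ over $B$, then
\[
\D(L(Y))\le e^{5/2}\,|J|\,(2|X|+|Y|)\,\D(L(X)).
\]}
\pf For the first inequality we may assume $Y\in M^n$. Use Remark 4.4 with
$A=b$, so that $A_t=L(tS)$, and put $V=\widehat{a\cdot Y}$. By (2.1) and (4.2),
applied to the two blocks,
\[
\|W^{-1/2}VH^{1/2}\|_2\le|Y|/t.
\]
By 4.2(i) we have $(T-V)r=1+(t^2\eta(G)-V)r$, where $\eta$ is formed from
$\hat a$. Determinants are invariant under similarity, so 4.3(i) and (iv) give
\begin{align*}
\D((T-V)r)&\le\big\|1+W^{-1/2}(t^2\eta(G)-V)H^{1/2}\cdot H^{-1/2}rW^{1/2}\big\|_1\\
&\le2+|Y|/t.
\end{align*}
Now $\D(T-V)=\D_\e(L(Y))$. Using (4.4) and letting $\e\to0$ we obtain
\[
\D(L(Y))\le\sqrt e\,(2+|Y|/t)\,\D(L(tS)).
\]
The choice $t=1$ gives the first inequality. For the second take $t=|X|$, and
note that $\D(L(|X|S))\le e^2|X|\,|J|\,\D(L(X))$ by 5.1(iv) and 3.4. \qed
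\medskip

Since $\D(S_1)=e^{-1/2}$, the example $L(x)=x$ with $Y$ a large scalar shows
that the factor $\sqrt e$ is optimal.

\head{6.2.} The {\em capacity} of $a\in N^n$ is
\[
\capa(a)=\inf\Big\{\sum_j\|ua_jv\|_2^2:\ u,v\in N\text{ invertible},\
\D(u)=\D(v)=1\Big\}.
\]
For $N=\Mat_k(\C)$ this is the $k$-th root of Gurvits's capacity \cite{Gu}, and
Mai and Speicher \cite{MS} showed that $\D(a\cdot S)=e^{-1/2}\capa(a)^{1/2}$.
Up to constants, their formula holds for every tuple with a conjugate system.

\head{6.3. Theorem.} {\em If $X$ has a conjugate system $J$ over $B$, then for
all $a\in N^n$ and $b\in N\wox B$,
\[
\D(b-a\cdot X)\ge e^{-3/2}\,|J|^{-1}\capa(a)^{1/2},\qquad
\D(a\cdot X)\le|X|\capa(a)^{1/2}.
\]}
\pf Use Remark 4.4 with $A=b-a\cdot X$. By (4.2) and homogeneity,
\[
t^2\capa(a)\D(h_2)\le\D(w_1),\qquad t^2\capa(a)\D(h_1)\le\D(w_2).
\]
Hence $t^2\capa(a)\D(H)\le\D(W)$. By 4.3(i), $\D(r)^2\D(W)\le\D(H)$. So (4.4)
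gives, as $\e\to0$,
\[
\D(b-a\cdot(X+tS))\ge e^{-1/2}\,t\capa(a)^{1/2}.
\]
Take $t=1/|J|$ and apply 5.1(ii). The second inequality follows from (2.1),
since $\D(a\cdot X)\le\|u(a\cdot X)v\|_2$ when $\D(u)=\D(v)=1$. \qed

\head{6.4.} Let $P$ be a polynomial with coefficients in $N\wox B$, evaluated
by substituting $1\ox Y_j$ for $x_j$. Higman's linearization consists in
repeated use of the identity
\[
\begin{pmatrix}1&u\\0&1\end{pmatrix}
\begin{pmatrix}p&-u\\v&1\end{pmatrix}
\begin{pmatrix}1&0\\-v&1\end{pmatrix}
=\begin{pmatrix}p+uv&0\\0&1\end{pmatrix}.
\]
It produces a pencil $L$ over $\Mat_k(N)$ which differs from $P\oplus1_{k-1}$
by elementary row and column operations. Here $k$ depends only on the number
and the lengths of the monomials of $P$. Thus $\D(P(Y))=\D(L(Y))^k$ and
$\dim\ker P(Y)=k\dim\ker L(Y)$ for every $Y$.

\head{6.5. Corollary.} {\em Suppose $X$ has a conjugate system $J$ over $B$.

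{\rm(i)} For $P$ and $k$ as in 6.4, $\dim\ker P(X)=\dim\ker P(S)$, and for
every $Y$
\[
\D(P(Y))\le\big(e^{5/2}|J|(2|X|+|Y|)\big)^k\,\D(P(X)).
\]

{\rm(ii)} Let $B=\C$ and $F\in\C\langle x_1,\dots,x_n\rangle^n$. The kernel of
the Jacobian $\p F(X)=((\p_jF_i)(X))\in\Mat_n(M\wox M^{op})$ has the same
dimension as that of $\p F(S)$. If for some $l$ the map
$F:\Mat_l(\C)^n\to\Mat_l(\C)^n$ has invertible differential at some point, then
$\D(\p F(X))>0$.}

\pf Part (i) follows from 6.4, 3.4, 5.1 and 6.1. For (ii), evaluate the two
tensor legs of $\p F$ at different tuples. With one leg fixed we get a
polynomial in the other, whose coefficient algebra $N$ consists of the matrices
over the fixed leg. Also $J$ is a conjugate system for $X$ in $M^{op}$. So we
may apply (i) to each leg in turn. This proves the assertion on kernels, and
gives $\D(\p F(Y))\le C\,\D(\p F(X))$ with $C<\infty$ for every $Y$. For
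$Y\in\Mat_l(\C)^n$, the operator $\p F(Y)$ is the differential of $F$ at $Y$.
\qed

\section{Small Singular Values and Brown Measures}

\head{7.1.} From now on $B=\C$. In this section pencils have coefficients in
$\Mat_k(\C)$. Such a pencil is {\em full} if it is invertible over the free
field, or equivalently if its value at some tuple of matrices is invertible
(see \cite{Co}, \cite{GGOW}). Full pencils form an open set, stable under
adjoints. The induction below is a quantitative variant of the reduction to
smaller pencils in \cite{MSY}.

\head{7.2. Lemma.} {\em Let $\cal K$ be a compact set of full $k\times k$
pencils, let $\rho>0$ and put $\alpha_k=1/(2^k-1)$. There is $C$ such that
\[
t\,\mu_{|L(X+tS)|}([0,\e])\le C\e^{\alpha_k}
\]
whenever $L\in\cal K$, $\max\|X_j\|\le\rho$, $0<t\le1$ and $\e>0$.}

\pf The positive constants $c,C$ below depend only on $\cal K$ and $\rho$. Put
$A=L(X+tS)$. Let $p,q$ be the spectral projections of $|A|,|A^*|$ for $[0,\e]$,
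and let $m=\ph(p)=\ph(q)$. We may assume $m>0$ and $\e\le1$.

A constant full pencil is an invertible matrix. So, by compactness, if
$\sum\|a_j\|_2^2$ is small enough then $\|A^{-1}\|\le C$, and the assertion is
clear. Assume therefore that $\sum\|a_j\|_2^2\ge c$. Let $\lambda,\lambda'$ be
the least eigenvalues of $E(p),E(q)$. In Remark 4.4, applied to $L(X)$, we have
$h_1\ge E(q)/2\e$ and $h_2\ge E(p)/2\e$. So (4.3) gives
\[
t^2\lambda\lambda'\le C\e^2. \tag{7.1}
\]
For $k=1$ we have $\lambda=\lambda'=m$, and this proves the lemma.

Let $k>1$, put $\alpha=\alpha_{k-1}$, and assume the lemma for $k-1$. We claim
that
\[
tm\le C\e^\alpha\qquad\text{or}\qquad\lambda\ge c\,m\,(tm)^{2/\alpha}. \tag{7.2}
\]
Put $\sigma=(2\lambda/m)^{1/2}$. If $\sigma>1/2$ the second alternative holds,
so let $\sigma\le1/2$. Choose an isometry $V:\C^{k-1}\to\C^k$ whose range is
orthogonal to an eigenvector of $E(p)$ for $\lambda$, and put $e=VV^*$. Then
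$\ph(p(1-e)p)\le\lambda$. By Chebyshev's inequality there is a projection
$p'\le p$ with $\ph(p')\ge m/2$ and $\|(1-e)p'\|\le\sigma$. For $\xi$ in the
range of $p'$,
\[
\|e\xi\|\ge\|\xi\|/2,\qquad\|Ae\xi\|\le(\e+C\sigma)\|\xi\|.
\]
Thus $AV$ has norm at most $C(\e+\sigma)$ on the range of $V^*p'$, whose range
projection has normalized trace at least $m/2$.

The pencil $LV$ has rank $k-1$ over the free field. So deleting a suitable row
leaves a full pencil $L'$. As fullness is open and the pairs $(L,V)$ form a
compact set, $L'$ can be chosen in a fixed compact set of full pencils. By the
min-max principle,
\[
\mu_{|L'(X+tS)|}([0,C(\e+\sigma)])\ge m/2.
\]
The induction hypothesis gives $tm\le C(\e+\sigma)^\alpha$. According as
$\sigma\le\e$ or $\sigma>\e$, this yields the first or the second alternative
of (7.2).

The same argument for the adjoint pencil gives (7.2) with $\lambda'$ in place
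of $\lambda$. If the first alternative holds in either case we are done, since
$\alpha\ge\alpha_k$. Otherwise (7.1) gives $(tm)^{2+4/\alpha}\le C\e^2$. This
is the assertion, because $1+2/\alpha=1/\alpha_k$. \qed

\head{7.3. Theorem.} {\em Suppose $X$ has a conjugate system $J$ and $L$ is a
full $k\times k$ pencil. Then, with $\gamma=2^{-k-1}$,
\[
\mu_{|L(X)|}([0,\e])\le C\e^\gamma,\qquad
0\le\log\D_\e(L(X))-\log\D(L(X))\le C\e^\gamma
\]
for all $\e>0$. The constant is uniform when $L$ ranges over a compact set of
full pencils and $|J|$ and the $\|X_j\|$ are bounded.}

\pf Apply 5.1(ii) and 3.4(ii) to $\hat L$, and then Lemma 7.2. For $0<t\le1$
this gives
\[
\mu_{|L(X)|}([0,\e])\le2t|J|/\pi+C\e^{\alpha_k}/t.
\]
For $\e\le1$ take $t=\e^{\alpha_k/2}$; for $\e>1$ the first bound is trivial.
The second follows from the first by integrating $\frac12\log(1+\e^2/x^2)$ by
parts against $\mu_{|L(X)|}$. \qed

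\head{7.4.} Every element of the free field has a representation $f=uL^{-1}v$,
where $L$ is a full pencil, of size $k$ say, and $u$ and $v$ are a scalar row
and column \cite{Co}. If $f$ is selfadjoint it has a {\em selfadjoint
representation}, one with $L=L^*$ and $v=u^*$. Indeed
$f=w\hat L^{-1}w^*$ with $w=2^{-1/2}(v^*,u)$.

We recall the following from \cite{HS}. The affiliated operators $A$ with
$\tau(\log^+|A|)<\infty$ form an algebra $M^\D$. On it $\D$ is multiplicative
and is computed on triangular matrices from the diagonal. The Brown measure of
$A\in M^\D$ is the Riesz measure of the subharmonic function
$z\mapsto\log\D(z-A)$, and it is a probability measure.

If $X$ has a conjugate system, Theorem 7.3 shows that $L(X)$ is invertible in
$\Mat_k(M)^\D$. Hence $f(X)=uL(X)^{-1}v\in M^\D$. We write
$V_X(z)=\log\D(z-f(X))$.

\head{7.5. Theorem.} {\em Suppose $X$ has a conjugate system $J$, and let $f$
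be a nonconstant rational function with a representation of size $k$.

{\rm(i)} $\sup_{z\in\C}|V_X(z)-V_S(z)|\le(2k+1)\frac\pi2|X-J|$.

{\rm(ii)} If the representation is selfadjoint, then
$d_K(\mu_{f(X)},\mu_{f(S)})\le(k+\frac12)|X-J|$.

{\rm(iii)} $V_X$ is locally H\"older continuous with an exponent $\beta>0$
depending only on $k$. The Brown measure of $f(X)$ gives mass $O(\delta^\beta)$
to discs of radius $\delta$, locally uniformly.

{\rm(iv)} Suppose $X^{(m)}\to X$ in distribution, with uniformly bounded norms
and free Fisher information. Then $V_{X^{(m)}}\to V_X$ locally uniformly, and
the Brown measures of $f(X^{(m)})$ converge weakly to that of $f(X)$.}

\pf We have the factorization
\[
L_z:=\begin{pmatrix}z&u\\v&L\end{pmatrix}
=\begin{pmatrix}1&uL^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}z-f&0\\0&L\end{pmatrix}
\begin{pmatrix}1&0\\L^{-1}v&1\end{pmatrix}. \tag{7.3}
\]
Since $z-f\ne0$ in the free field, $L_z$ is full for every $z$. Taking
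determinants,
\[
V_X(z)=(k+1)\log\D(L_z(X))-k\log\D(L(X)), \tag{7.4}
\]
and all terms are finite. Now (i) follows from 3.4(i) and 5.1(iii).

In (ii), for real $z$, (7.3) is a congruence by an invertible affiliated
operator. Such a congruence $A'=Q^*AQ$ preserves the trace of the negative
spectral projection. Indeed, if $p'$ is that projection for $A'$, the range
projection of $Qp'$ is equivalent to $p'$ and meets $1_{[0,\infty)}(A)$
trivially. This gives one inequality, and the other follows by symmetry. Hence
\[
\mu_{f(X)}((z,\infty))=(k+1)\mu_{L_z(X)}((-\infty,0))-k\mu_{L(X)}((-\infty,0)),
\]
and (ii) follows from 3.4(ii) and 5.1(iii).

Let $V_{X,\e}$ be the right side of (7.4) with $\D_\e$ in place of $\D$. By
Theorem 7.3, $|V_X-V_{X,\e}|\le C\e^\gamma$ on compact sets for $\e\le1$, where
$\gamma=2^{-k-2}$. By (3.1), $V_{X,\e}$ is Lipschitz with constant $(k+1)/\e$.
Optimizing in $\e$ gives H\"older continuity with $\beta=\gamma/(1+\gamma)$.
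By Jensen's formula, $\log2$ times the mass of a disc of radius $\delta$ is at
most the oscillation of $V_X$ on the concentric disc of radius $2\delta$. This
proves (iii).

In (iv), $V_{X^{(m)},\e}\to V_{X,\e}$ locally uniformly for each $\e$, by
polynomial approximation of the logarithm. The error $C\e^\gamma$ is uniform in
$m$. So the potentials converge locally uniformly, and their Riesz measures
converge vaguely. All of these are probability measures, so the convergence is
weak. \qed

\section{The Central Limit Theorem}

No regularity is assumed of the summands in this section. We obtain the
conjugate variables from a cumulant expansion. Related expansions are used to
bound Fisher information in \cite{OA} and \cite{Je}.

\head{8.1. Theorem.} {\em For each $n$ there are $C_n,\delta_n>0$ with the
following property. Let $Y^{(1)},\dots,Y^{(m)}$ be freely independent centered
selfadjoint $n$-tuples with $\|Y^{(i)}_j\|\le\delta\le\delta_n$. Suppose that
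$X=\sum_iY^{(i)}$ satisfies $\tau(X_jX_l)=\delta_{jl}$. Then $X$ has a
conjugate system $J$, and
\[
d(X,S)\le\tfrac\pi2|X-J|\le C_n\delta.
\]}
\pf For a word $w=j_1\cdots j_p$ let $\kappa(w)$ be the free cumulant of
$X_{j_1},\dots,X_{j_p}$. It is the sum of the corresponding cumulants of the
$Y^{(i)}$. In the formula for a cumulant in terms of moments \cite{NS} there
are at most $4^p$ terms, with coefficients bounded by $4^p$. Terms with a
singleton vanish. For $Y^{(i)}$, each other product of moments is at most
$\delta^{p-2}\sum_j\|Y_j^{(i)}\|_2^2$ in modulus. Therefore
\[
|\kappa(w)|\le n\,16^p\delta^{p-2}\qquad(p\ge2).
\]
Put $\theta=\sum_{p\ge3}p\,n^{p+1}32^p\delta^{p-2}$. Choose $\delta_n$ so small
that $\theta\le3/4$ and $\theta=O_n(\delta)$.

On $\C\langle x_1,\dots,x_n\rangle$ write $\tau(h)=\tau(h(X))$ and
$\|h\|=\|h(X)\|_2$. Let $D_j=({\rm id}\ox\tau)\p_j$ and
$D_w=D_{j_1}\cdots D_{j_p}$. For a monomial $h$,
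\[
D_wh=\sum_{h=h_0x_{j_1}h_1\cdots x_{j_p}h_p}h_0\,\tau(h_1)\cdots\tau(h_p).
\]
If $\bar v$ denotes the reversed word, then
\[
\tau(g^*h)=\overline{\tau(g)}\tau(h)
+\sum_{v,w\ne\emptyset}\kappa(\bar vw)\,\tau((D_vg)^*D_wh). \tag{8.1}
\]
To see this for monomials, expand $\tau(g^*h)$ over noncrossing partitions.
Those in which no block meets both $g^*$ and $h$ give the first term. In any
other partition consider the outermost such block, and let $\bar v$ and $w$ be
its letters in $g^*$ and in $h$. Summing over the remaining blocks produces the
trace of each gap of this block, the trace of the segment before it and the
trace of the segment after it. This is the second term.

We claim that $\sum_j\|D_jh\|^2\le4\|h\|^2$ for every polynomial $h$, and argue
by induction on the degree. Put $\sigma^2=\sum_j\|D_jh\|^2$. The $D_j$ lower
the degree, so $\|D_wh\|\le2^{|w|-1}\sigma$ by the induction hypothesis. In
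(8.1) with $g=h$, the terms with $|v|=|w|=1$ add up to $\sigma^2$. Those with
$|v|+|w|\ge3$ have total modulus at most $\theta\sigma^2$. Hence
$\|h\|^2\ge(1-\theta)\sigma^2\ge\sigma^2/4$, as claimed.

Now take $g=x_j$ in (8.1). It gives
\[
|\tau(x_jh)-\tau(D_jh)|\le\sum_{|w|\ge2}|\kappa(jw)|\,2^{|w|}\|h\|\le\theta\|h\|.
\]
Since $\tau(D_jh)=(\tau\ox\tau)(\p_jh)$, the Riesz representation theorem shows
that $J_j$ exists and $\|X_j-J_j\|_2\le\theta$. Thus $|X-J|\le\sqrt n\,\theta$,
and 5.1(iii) completes the proof. \qed

\head{8.2. Corollary.} {\em Let $X^{(m)}$ be the sum of $m$ free copies of a
bounded centered selfadjoint tuple with identity covariance, divided by
$\sqrt m$. There is $C$ such that, for all sufficiently large $m$ and every
nonconstant rational function $f$ with a representation of size $k$,
\[
\sup_{z\in\C}\big|\log\D(z-f(X^{(m)}))-\log\D(z-f(S))\big|\le Ck/\sqrt m .
\]
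If the representation is selfadjoint, then also
\[
d_K(\mu_{f(X^{(m)})},\mu_{f(S)})\le Ck/\sqrt m .
\]
Neither $C$ nor the threshold for $m$ depends on $f$.}

\pf Combine Theorems 8.1 and 7.5. \qed

\head{8.3. Remark.} The rate is optimal already for $f=x_1$, if the first
coordinate of the summand has a nonzero third moment. Then the $X_1^{(m)}$ are
uniformly bounded and their third moments have exact order $m^{-1/2}$, so the
Kolmogorov distance cannot be of smaller order.

\end{document}
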